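\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,enumerate}

\newcommand{\ep}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\one}[1]{\mathbf{1}\{#1\}}
\newcommand{\psum}{\sideset{}{^*}\sum}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The number of $n\times n$ integer matrices having a prescribed eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How many $n\times n$ integer matrices with entries in $[-k,k]$ have a given integer as an eigenvalue? How many have a given algebraic integer as an eigenvalue, or a characteristic polynomial that factors? For every $n\ge2$ we answer the first question by an asymptotic formula with two main terms and a power-saving error term, uniformly in the eigenvalue; this sharpens and extends a theorem of Martin and Wong on $2\times2$ matrices. For the second question we find the exact exponent of $k$, and in doing so prove the conjecture of Habegger, Ostafe, and Shparlinski that at most $k^{n(n-1)/2+o(1)}$ of these matrices share a characteristic polynomial. For the third we obtain an asymptotic formula, which confirms a conjecture of Rivin.
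\end{abstract}

\maketitle

\section{Introduction}

An integer matrix written down at random will seldom have an integer eigenvalue, and its characteristic polynomial will seldom factor at all. How seldom? And how does the answer depend on the eigenvalue that we ask for? Martin and Wong \cite{MW} answered these questions for $2\times2$ matrices, with an error term that is smaller than the main term by one logarithm. Our aim is to answer them for matrices of every size, with an error term that is smaller by a power, and to treat irrational eigenvalues as well.

For integers $n\ge2$ and $k\ge2$, let $\M_n(k)$ be the set of $n\times n$ integer matrices with entries in $[-k,k]$. Let $\M_n^\lambda(k)$ be the subset of matrices having $\lambda$ as an eigenvalue, and put $\M_n^\Z(k)=\bigcup_{\lambda\in\Z}\M_n^\lambda(k)$. Every matrix in $\M_n(k)$ has operator norm at most $nk$, so only $|\lambda|\le nk$ is of interest. The main theorem of \cite{MW} is that
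\begin{equation}
|\M_2^\lambda(k)|=\frac{24V(\lambda/k)}{\pi^2}\,k^2\log k+O(k^2)
\label{MW formula}
\end{equation}
for all integers $|\lambda|\le2k$, where $V$ is an explicit piecewise elementary function. To state our first result, we write
\[
\sigma_\omega(t)=\vol_{n-1}\{x\in[-1,1]^n\colon \omega\cdot x=t\}
\]
for the volume of a slice of the cube orthogonal to the unit vector $\omega$.

\begin{theorem}
Let $n\ge2$, and define
\begin{equation}
V_n(\delta)=\frac{n-1}{2\zeta(n)}\int_{S^{n-1}}\prod_{i=1}^n\sigma_\omega(\delta\omega_i)\,d\omega,
\label{V definition}
\end{equation}
where $d\omega$ is surface measure on the unit sphere. There is a bounded function $U_n$ on $[-n,n]$, continuous except at $\pm1$ and given explicitly in equation~\eqref{U definition} below, such that
\[
|\M_n^\lambda(k)|=V_n(\lambda/k)\,k^{n^2-n}\log k+U_n(\lambda/k)\,k^{n^2-n}+O\big(k^{n^2-n-1/2+\ep}\big)
\]
for every integer $|\lambda|\le nk$ and every $\ep>0$. The implied constant depends only on $n$ and $\ep$.
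\label{main theorem}
\end{theorem}

The function $V_n$ is continuous, and it is positive on $(-n,n)$, as one sees by taking $\omega$ near $(1,\dots,1)/\sqrt n$. When $n=2$, comparison with \eqref{MW formula} gives $V_2=24V/\pi^2$, and the theorem resolves the term $O(k^2)$ there into $U_2(\lambda/k)k^2+O(k^{3/2+\ep})$. The discontinuities of $U_n$ are real: we will see that it drops by exactly $2n\cdot2^{n^2-n}$ as $|\delta|$ passes $1$. The matrices responsible are those that share a row or a column with $\lambda I$, which belong to $\M_n(k)$ only when $|\lambda|\le k$.

We can also count the matrices that have any integer eigenvalue, and these turn out to account for nearly all reducible characteristic polynomials.

\begin{corollary}
Let $C_n=\int_{-n}^nV_n(\delta)\,d\delta$ and $C_n'=\int_{-n}^nU_n(\delta)\,d\delta$ when $n\ge3$, and let $C_2$ and $C_2'$ be half of the corresponding integrals. Then
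\[
|\M_n^\Z(k)|=C_nk^{n^2-n+1}\log k+C_n'k^{n^2-n+1}+O_{n,\ep}\big(k^{n^2-n+1/2+\ep}\big).
\]
The same formula holds for the number of matrices in $\M_n(k)$ whose characteristic polynomial is reducible over $\Q$.
\label{main corollary}
\end{corollary}

To deduce the corollary we must know that factors of higher degree are rare. This is supplied by the next theorem, in which $\chi_M$ denotes the characteristic polynomial of $M$.

\begin{theorem}
Let $g\in\Z[x]$ be monic of degree $d$, where $1\le d\le n$. Then
\[
\#\{M\in\M_n(k)\colon g\mid\chi_M\}\ll_{n,\ep}k^{n^2-dn+d(d-1)/2+\ep},
\]
uniformly in $g$. In particular, at most $O_{n,\ep}(k^{n(n-1)/2+\ep})$ matrices in $\M_n(k)$ have any given characteristic polynomial.
\label{factor theorem}
\end{theorem}

The exponent is best possible for all $n$ and $d$. Indeed, let $\lambda$ be a fixed algebraic integer of degree $d\le n$, with minimal polynomial $g$. By the theorem of Eskin, Mozes, and Shah \cite{EMS} (or trivially, if $d=1$), for large $k$ there are $\gg_g k^{d(d-1)/2}$ integer $d\times d$ matrices with entries in $[-k,k]$ and characteristic polynomial $g$. Each is the upper left corner of $(2k+1)^{n(n-d)}$ block upper triangular matrices in $\M_n(k)$. Together with Theorem~\ref{factor theorem}, this shows that
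\[
|\M_n^\lambda(k)|=k^{n^2-dn+d(d-1)/2+o(1)}.
\]
Similarly, the number of matrices in $\M_n(k)$ all of whose eigenvalues are integers is $k^{n(n+1)/2+o(1)}$, the lower bound coming from triangular matrices.

Let us compare these results with earlier work. Katznelson \cite{K} proved that the number of singular integer matrices in the dilate $k\mathcal B$ of a bounded convex open set containing the origin is $c_{\mathcal B}k^{n^2-n}\log k+O(k^{n^2-n})$. Martin and Wong point out that \eqref{MW formula} can be derived from this theorem, and that the derivation applies in principle to matrices of any size. The leading term in Theorem~\ref{main theorem} should therefore be regarded as implicit in \cite{K}, and like Katznelson we sort singular matrices by their kernels. What is new is the second term and the power saving, uniformly in $\lambda$. The only case in which we know of an earlier power saving is $n=2$, $\lambda=0$, which amounts to the equation $x_1x_2=x_3x_4$. In that case the error terms of Ayyad, Cochrane, and Zheng \cite{ACZ} and of Shi \cite{Shi}, the latter being $O(k^{547/416+\ep})$, are smaller than ours.

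The order of magnitude of $|\M_n^\Z(k)|$ also follows from \cite{K}; see \cite[Theorem 2.1]{AO}. Rivin \cite[Conjecture 12]{R} conjectured that reducible characteristic polynomials have the same order of magnitude $k^{n^2-n+1}\log k$, and Anderson and O'Dorney \cite{AO} proved partial results in this direction. Corollary~\ref{main corollary} establishes Rivin's conjecture. It does not settle the stronger conjecture of \cite{AO}, which covers all Galois groups other than $S_n$.

The last assertion of Theorem~\ref{factor theorem} is Conjecture 1.1 of Habegger, Ostafe, and Shparlinski \cite{HOS}, whose own uniform bound has exponent close to $n^2-n$. For $n=3$ it was recently proved by Habegger \cite{H}, in the sharper form $O(k^3(\log k)^6)$. Browning, Gundlach, and Sawin \cite{BGS} use Fourier analysis to obtain a new uniform bound for general $n$, and they also consider reducible characteristic polynomials. (We have seen only excerpts of \cite{BGS} and do not quote its exponents.) To our knowledge the conjectured exponent has not previously been reached for any $n\ge4$. For a \emph{fixed} characteristic polynomial there are asymptotic formulas, from the irreducible case \cite{EMS} to the general case treated by Luo, Song, and Zeng \cite{LSZ}, who also bound the contribution of each similarity class with the exponent of our Proposition~\ref{key proposition}. The constants in those results depend on the polynomial, so they cannot be summed over polynomials as we need.

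We prove Theorem~\ref{main theorem} by a form of Dirichlet's hyperbola method: a singular matrix has either a short kernel vector or a column lattice of small determinant. For Theorem~\ref{factor theorem} we replace $\Z^n$ by an average over nearby lattices and unfold the average, in the tradition of Siegel \cite{Sie} and of Duke, Rudnick, and Sarnak \cite{DRS}. An upper bound requires only positivity, not equidistribution, and this is why the argument can be made uniform. Other borrowed ideas are credited where they appear.

\section{Preliminaries about matrices and lattices}

Throughout, $\ep>0$ and $0<\theta<1$ are fixed, and implied constants depend at most on $n$, $\ep$, and $\theta$. We write $|x|$ for the Euclidean norm of a vector and $\|A\|$ for the operator norm of a matrix. Volumes in spaces of matrices refer to the Euclidean norm on the entries. A starred sum runs over primitive vectors of $\Z^n$.

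For a lattice $L$ of rank $r$ in a Euclidean space, let $\det L$ be its covolume, $L^*$ its dual, and $\ell_1\le\dots\le\ell_r$ its successive minima, and put $\ell(L)=\ell_r$. We use the following standard facts from the geometry of numbers (see \cite{C}). We have $\ell_1\cdots\ell_r\asymp\det L$, and $L$ has a basis $w_1,\dots,w_r$ with $|\sum x_iw_i|\asymp\max|x_i|\ell_i$ for all real $x_i$. Consequently
\begin{equation}
\#\{x\in L\colon|x|\le\rho\}\asymp\prod_{i=1}^r(1+\rho/\ell_i).
\label{ball count}
\end{equation}
The shortest nonzero vector of $L^*$ has length $\asymp1/\ell(L)$. If a subspace $W$ is spanned by vectors of $L$, then
\begin{equation}
\det(L\cap W)=\det L\cdot\det(L^*\cap W^\perp).
\label{duality}
\end{equation}
For primitive $u\in\Z^n$, the lattice $\Lambda_u=\Z^n\cap u^\perp$ has determinant $|u|$, and its dual is the orthogonal projection of $\Z^n$ to $u^\perp$.

We also need Davenport's lemma \cite{D} in the following form. If $\mathcal R\subset\R^m$ is a semialgebraic set of bounded complexity (that is, defined by boundedly many polynomial inequalities of bounded degree), and $\mathcal R$ lies in a coordinate box with sides $b_1,\dots,b_m\gg1$, then
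\begin{equation}
\#(\mathcal R\cap\Z^m)=\vol\mathcal R+O\big(b_1\cdots b_m/\min b_i\big).
\label{Davenport}
\end{equation}

For an $n\times n$ matrix $B$, let $\Delta(B)$ be the square root of the sum of the squares of its minors of order $n-1$. When $B$ is singular, this is the product of its $n-1$ largest singular values, and it is positive exactly when $B$ has rank $n-1$. For nonzero $u\in\R^n$, let $E_u$ be the space of real $n\times n$ matrices whose columns are orthogonal to $u$. Its dimension is
\[
D=n^2-n.
\]

\begin{lemma}
\begin{enumerate}[(a)]
\item If $B$ is an integer matrix of rank $n-1$ and $v$ is a primitive vector in its kernel, then $\Delta(B)=|v|\det(B\Z^n)$.
\item The function $\Delta^{-\theta}$ is integrable over bounded subsets of $E_{e_n}$.
\end{enumerate}
\label{Delta lemma}
\end{lemma}

\begin{proof}
The lattice $B\Z^n$ is the image under $B$ of the projection of $\Z^n$ to $v^\perp$. That projection has determinant $1/|v|$, and $B$ multiplies volumes in $v^\perp$ by $\Delta(B)$, which proves (a). For (b), we have $\Delta(Z)\ge|\det Z'|$, where $Z'$ is the upper left block of $Z$ of order $n-1$. Now $|\det Z'|$ is the product of the distances from each row of $Z'$ to the span of the preceding rows. Since $\theta<1$, we may integrate over the rows one at a time, beginning with the last, and each integral is bounded.
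\end{proof}

Next we recall how to count sublattices, and how to sieve them. If $L$ has rank $n-1$, then the number $a(m)$ of its sublattices of index $m$ satisfies the classical identity
\begin{equation}
\sum_{m\ge1}a(m)m^{-s}=\prod_{i=0}^{n-2}\zeta(s-i)\qquad(s>n-1).
\label{sublattice zeta}
\end{equation}
Hall's M\"obius function \cite{Hall} of a finite abelian group $G$ is multiplicative over Sylow subgroups, equals $(-1)^jp^{j(j-1)/2}$ on $(\Z/p\Z)^j$, and vanishes on other $p$-groups. Its characteristic property is that $\sum_{H\le G}\mu(G/H)$ is $1$ if $G$ is trivial and $0$ otherwise. By the $q$-binomial theorem,
\begin{equation}
\sum_{L'\subset L}\frac{\mu(L/L')}{[L:L']^s}=\prod_p\prod_{i=0}^{n-2}(1-p^{i-s}),\qquad
\sum_{L'\subset L}\frac{|\mu(L/L')|}{[L:L']^s}=\prod_p\prod_{i=0}^{n-2}(1+p^{i-s}),
\label{Mobius zeta}
\end{equation}
where $L'$ runs over sublattices of finite index. Both products converge for $s>n-1$. We put $\kappa=\zeta(2)\cdots\zeta(n)$ and $w(m)=a(m)/(\kappa m^n)$, so that \eqref{sublattice zeta} gives
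\begin{equation}
\sum_mw(m)=1,\qquad\sum_mw(m)m^\theta\ll1,\qquad\sum_mw(m)\log m=-\sum_{j=2}^n\frac{\zeta'(j)}{\zeta(j)}.
\label{weights}
\end{equation}

The following lemma says that the lattices $\Lambda_u$ are well proportioned on average.

\begin{lemma}
For $X\ge1$ we have $\displaystyle\psum_{|u|\le X}\frac{\ell(\Lambda_u)^\theta}{|u|^n}\ll X^{\theta/(n-1)}$.
\label{moment lemma}
\end{lemma}

\begin{proof}
Suppose that $|u|\le Y$ and $\ell(\Lambda_u)>H\ge1$. Lifting a shortest vector of $\Lambda_u^*$ to $\Z^n$, we find that $u$ lies in a primitive sublattice $\Pi\subset\Z^n$ of rank $2$ with $\det\Pi\ll Y/H$. Such a lattice contains $O(Y^2/\det\Pi)$ primitive vectors of length at most $Y$: this follows from \eqref{ball count} if $\ell(\Pi)\le Y$, and otherwise there are at most two. By a theorem of Schmidt \cite{Sch} (trivial when $n=2$), there are $O(t^n)$ primitive sublattices of rank $2$ with determinant at most $t$. Summing over $\Pi$, we see that the number of such $u$ is $O(Y^2(Y/H)^{n-1})$.

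We use this bound for $H=2^jY^{1/(n-1)}$, $j\ge0$, and the trivial bound $O(Y^n)$ for the remaining vectors. Since $\theta<n-1$, the sum of $\ell(\Lambda_u)^\theta$ over primitive $u$ with $|u|\le Y$ is $O(Y^{n+\theta/(n-1)})$. A dyadic summation over $Y$ finishes the proof.
\end{proof}

Finally, we recall some facts from the theory of the rational canonical form. A similarity class $\Or$ of real $n\times n$ matrices is determined by its invariant factors $f_1,f_2,\dots$, where $f_{j+1}\mid f_j$. The first is the minimal polynomial, and their product is the characteristic polynomial. We call $\Or$ \emph{integral} if every $f_j$ lies in $\Z[x]$, as happens when $\Or$ contains an integer matrix. The dimension of $\Or$ is
\begin{equation}
\dim\Or=n^2-\sum_{j\ge1}(2j-1)\deg f_j\le n^2-n.
\label{dimension}
\end{equation}
Call a vector $v$ \emph{maximal} for $A\in\Or$ if the space $\R[A]v$ has dimension $\deg f_1$. The vectors that are not maximal lie in at most $n$ proper subspaces, namely the kernels of $(f_1/q)(A)$ for the irreducible factors $q$ of $f_1$. If $v$ is maximal, then $\R[A]v$ has an $A$-invariant complement, on which $A$ has invariant factors $f_2,f_3,\dots$.

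\section{Enumeration theorems for prescribed eigenvalues}

For real $|\delta|\le n$, let $\K_\delta$ be the set of real matrices $B$ such that all entries of $B+\delta I$ lie in $[-1,1]$. This set is closed under transposition, and $\|B\|\le2n$ on it. Let $N(\delta,k)$ be the number of integer matrices of rank exactly $n-1$ in $k\K_\delta$. For $t\ge0$ define
\[
F_\delta(u,t)=\vol_D\{B\in\K_\delta\cap E_u\colon\Delta(B)>t\}.
\]
This is a bounded function that depends on $u$ only through its direction. Considering the columns of $B+\delta I$ one at a time shows that
\begin{equation}
F_\delta(\omega,0)=\prod_{i=1}^n\sigma_\omega(\delta\omega_i)\qquad(|\omega|=1).
\label{product of slices}
\end{equation}

\begin{lemma}
Let $L$ be a sublattice of finite index in $\Lambda_u$, and let $t\ge0$. Among the matrices $B\in k\K_\delta$ with $\Delta(B)>tk^{n-1}$, the number whose columns lie in $L$ is
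\begin{equation}
\frac{k^D}{(\det L)^n}\Big(F_\delta(u,t)+O\big((\ell(L)/k)^\theta\big)\Big),
\label{columns in L}
\end{equation}
and the number whose columns generate $L$ is
\begin{equation}
\frac{k^D}{(\det L)^n}\Big(\kappa^{-1}F_\delta(u,t)+O\big((\ell(L)/k)^\theta\big)\Big).
\label{columns generate L}
\end{equation}
\label{one lattice}
\end{lemma}

\begin{proof}
Each matrix being counted has $n-1$ independent columns of length at most $2nk$. If $\ell(L)>2nk$ there are no such matrices, and \eqref{columns in L} holds because $F_\delta$ is bounded. Otherwise, express the columns in the basis $w_1,\dots,w_{n-1}$ of $L$ described before equation~\eqref{ball count}. The conditions on $B$ then define a semialgebraic subset of $\R^D$ of bounded complexity and of volume $k^DF_\delta(u,t)/(\det L)^n$. It lies in a box with sides $\asymp k/\ell_i$, each repeated $n$ times. By \eqref{Davenport} the error in counting its integer points is $O(k^D(\det L)^{-n}\ell(L)/k)$, which gives \eqref{columns in L}.

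To detect the condition $B\Z^n=L$, we multiply the count \eqref{columns in L} for a sublattice $L'\subset L$ by $\mu(L/L')$ and sum over $L'$. Since $\det L'=[L:L']\det L$ and $\ell(L')\le[L:L']\ell(L)$, equation~\eqref{columns generate L} follows from \eqref{Mobius zeta}, with $s=n$ for the main term and $s=n-\theta$ for the error term.
\end{proof}

A kernel vector can have length of order $k^{n-1}$, and at that length the error term in Lemma~\ref{one lattice} is as large as the main term. The next lemma uses only lattices whose determinants are at most about the square root of this size.

\begin{lemma}
With $X=k^{(n-1)/2}$, we have $N(\delta,k)=k^DS(\delta,X)+O(k^{D-\theta/2})$, where
\[
S(\delta,X)=\frac12\psum_{|u|\le X}\frac{F_\delta(u,0)}{|u|^n}+\frac12\sum_{m\ge1}w(m)\psum_u\frac{F_\delta(u,m|u|/X)}{|u|^n}.
\]
\label{hyperbola}
\end{lemma}

\begin{proof}
Each matrix $B$ counted by $N(\delta,k)$ has exactly two primitive kernel vectors $\pm v$.

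{\em$\bullet$ Case 1: $|v|\le X$.} The equation $Bv=0$ says that the columns of the transpose of $B$ lie in $\Lambda_v$. By \eqref{columns in L} with $t=0$, these matrices contribute $k^D$ times the first term of $S(\delta,X)$. By Lemma~\ref{moment lemma}, the error is $O(k^{D-\theta}X^{\theta/(n-1)})=O(k^{D-\theta/2})$.

{\em$\bullet$ Case 2: $|v|>X$.} We sort these matrices by the lattice $L=B\Z^n$. It has some index $m$ in $\Lambda_u$, where $u$ is determined up to sign, and then $\det L=m|u|$ and $\ell(L)\le m\ell(\Lambda_u)$. By Lemma~\ref{Delta lemma}(a), the condition $|v|>X$ is equivalent to
\[
\Delta(B)>Xm|u|=(m|u|/X)\,k^{n-1},
\]
which no longer mentions $v$. Since $\Delta$ is bounded on $\K_\delta$, both the number of such $B$ and the volume $F_\delta(u,m|u|/X)$ vanish unless $m|u|\le cX$, where $c$ depends only on $n$. We apply \eqref{columns generate L} with $t=m|u|/X$ to each of the $a(m)$ lattices belonging to each remaining pair $(\pm u,m)$. The main terms add up to $k^D$ times the second term of $S(\delta,X)$. The error terms add up to
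\[
\ll k^{D-\theta}\sum_mw(m)m^\theta\psum_{|u|\le cX}\frac{\ell(\Lambda_u)^\theta}{|u|^n}\ll k^{D-\theta/2},
\]
by \eqref{weights} and Lemma~\ref{moment lemma}.
\end{proof}

We can now define the second coefficient in Theorem~\ref{main theorem}:
\begin{multline}
U_n(\delta)=\lim_{y\to\infty}\bigg(\psum_{|u|\le y}\frac{F_\delta(u,0)}{|u|^n}-\frac{2V_n(\delta)}{n-1}\log y\bigg)+\frac{V_n(\delta)}{n-1}\sum_{j=2}^n\frac{\zeta'(j)}{\zeta(j)}\\
+\frac1{2\zeta(n)}\int_{S^{n-1}}\int_{\K_\delta\cap E_\omega}\log\Delta(B)\,dB\,d\omega.
\label{U definition}
\end{multline}

\begin{lemma}
The limit in \eqref{U definition} exists, and $V_n(\delta)$ and $U_n(\delta)-2n\,2^D\one{|\delta|\le1}$ are continuous on $[-n,n]$. Uniformly for real $|\delta|\le n$, we have
\[
N(\delta,k)=k^D\big(V_n(\delta)\log k+U_n(\delta)\big)+O(k^{D-\theta/2}).
\]
\label{corank one}
\end{lemma}

\begin{proof}
For nonzero $u\in\R^n$, let $R_u$ be the reflection that exchanges $e_n$ and $u/|u|$ (the identity, if these are equal). Then $Z\mapsto R_uZ$ is an isometry from $E_{e_n}$ to $E_u$ that preserves $\Delta$. Setting $\mathcal C_Z=\{u\ne0\colon R_uZ\in\K_\delta\}$, we obtain
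\begin{equation}
F_\delta(u,t)=\int\one{u\in\mathcal C_Z}\one{\Delta(Z)>t}\,dZ.
\label{F as integral}
\end{equation}
Here and below, $Z$ runs over the matrices in $E_{e_n}$ with $\|Z\|\le2n$.

Each $\mathcal C_Z$ is a cone. These cones are fibres of a single semialgebraic set in the variables $(u,Z,\delta)$, so they have bounded complexity. Let $\alpha_Z$ be the surface measure of $\mathcal C_Z\cap S^{n-1}$ divided by $\zeta(n)$. By \eqref{Davenport} and ordinary M\"obius inversion, for $y\ge1$ the cone contains $\alpha_Zy^n/n+O(y^{n-1}\log2y)$ primitive vectors of length at most $y$. Partial summation gives
\begin{equation}
\psum_{u\in\mathcal C_Z,\ |u|\le y}|u|^{-n}=\alpha_Z\log y+\beta_Z+O(y^{-\theta})
\label{cone sum}
\end{equation}
for a number $\beta_Z\ll1$, uniformly in $Z$ and $\delta$. This formula remains true for $0<y<1$, because there the sum is empty and $1+|\log y|\ll y^{-\theta}$. Taking limits from the left shows that it also holds with the condition $|u|<y$.

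By Fubini's theorem and equations \eqref{V definition}, \eqref{product of slices}, and \eqref{F as integral}, we have $\int\alpha_Z\,dZ=2V_n(\delta)/(n-1)$. Integrating \eqref{cone sum} over $Z$ therefore shows that the limit in \eqref{U definition} exists, uniformly in $\delta$, and equals $\int\beta_Z\,dZ$. Likewise the last term of \eqref{U definition} equals $\frac12\int\alpha_Z\log\Delta(Z)\,dZ$, which converges absolutely by Lemma~\ref{Delta lemma}(b).

Now we insert \eqref{F as integral} into the definition of $S(\delta,X)$, and apply \eqref{cone sum} with $y=X$ in the first term and with $y=X\Delta(Z)/m$ in the second. This gives
\[
S(\delta,X)=\frac12\int\bigg(\alpha_Z\log X+\beta_Z+\sum_mw(m)\Big(\alpha_Z\log\frac{X\Delta(Z)}m+\beta_Z\Big)\bigg)dZ+O(X^{-\theta}),
\]
where the error has been estimated by \eqref{weights} and Lemma~\ref{Delta lemma}(b). Since $\log X=\frac{n-1}2\log k$, equation~\eqref{weights} shows that the main term is $V_n(\delta)\log k+U_n(\delta)$. The formula for $N(\delta,k)$ follows from Lemma~\ref{hyperbola}, as $X\ge k^{1/2}$.

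It remains to discuss continuity. If $\omega$ has at least two nonzero coordinates, then $\sigma_\omega$ is a multiple of a convolution of at least two uniform densities, and so is continuous. By \eqref{product of slices}, the function $F_\delta(u,0)$ is thus continuous in $\delta$ unless $u$ lies on a coordinate axis. For the $2n$ primitive vectors $\pm e_i$ it equals $2^D\one{|\delta|\le1}$. Dominated convergence shows that $V_n$ is continuous. It also shows that the last term of \eqref{U definition} is continuous, because for each $\delta$ the pairs $(\omega,B)$ with some $B_{ii}+\delta=\pm1$ form a null set. Since the limit in \eqref{U definition} is uniform, the lemma follows.
\end{proof}

All of our remaining needs are met by one upper bound, which we prove in Sections~\ref{cyclic section} and~\ref{key section}. We first show how the results of the introduction follow from it.

\begin{proposition}
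For every similarity class $\Or$ of $n\times n$ matrices,
\[
|\M_n(k)\cap\Or|\ll k^{(\dim\Or)/2+\ep},
\]
where the implied constant depends only on $n$ and $\ep$.
\label{key proposition}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{factor theorem} assuming Proposition~\ref{key proposition}]
Write $\chi_M=gh$. The polynomial $h\in\Z[x]$ is monic of degree $n-d$, and its roots have modulus at most $nk$. Its coefficient of $x^{n-d-j}$ is therefore $O(k^j)$, so there are $O(k^{(n-d)(n-d+1)/2})$ choices for $h$. Each product $gh$ is the characteristic polynomial of $O(1)$ similarity classes, and by \eqref{dimension} each class contributes $O(k^{n(n-1)/2+\ep})$ matrices. The exponents add up to $n^2-dn+d(d-1)/2+\ep$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main theorem}]
The number of $M\in\M_n^\lambda(k)$ for which $M-\lambda I$ has rank $n-1$ is $N(\lambda/k,k)$. If the rank is smaller, then $(x-\lambda)^2\mid\chi_M$. Since $n^2-2n+1\le D-1$, Theorem~\ref{factor theorem} gives
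\begin{equation}
|\M_n^\lambda(k)|=N(\lambda/k,k)+O(k^{D-1+\ep}).
\label{small rank}
\end{equation}
We may assume that $\ep<1/2$, and the theorem follows from Lemma~\ref{corank one} with $\theta=1-2\ep$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main corollary}]
For an integer matrix $B$ of rank $n-1$, consider the set of real $t$ for which $B+tI$ has all its entries in $[-k,k]$. If this set is nonempty, it is a closed subinterval of $[-nk,nk]$ with integer endpoints, so the number of integers in it exceeds its length by $1$. In that case $B\in\M_n((n+1)k)$, and by Lemma~\ref{corank one} there are $O(k^D\log k)$ such $B$. Summing over $B$ yields
\[
\sum_{|\lambda|\le nk}N(\lambda/k,k)=k\int_{-n}^nN(\delta,k)\,d\delta+O(k^D\log k).
\]
From \eqref{small rank} and Lemma~\ref{corank one} we deduce that
\begin{equation}
\sum_{\lambda\in\Z}|\M_n^\lambda(k)|=k^{D+1}\int_{-n}^n\big(V_n(\delta)\log k+U_n(\delta)\big)\,d\delta+O(k^{D+1/2+\ep}).
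\label{summed}
\end{equation}
The left-hand side counts each matrix once for each of its distinct integer eigenvalues. When $n\ge3$, Theorem~\ref{factor theorem} applied to the $O(k^2)$ polynomials $(x-\lambda)(x-\lambda')$ shows that only $O(k^{n^2-2n+3+\ep})=O(k^{D+\ep})$ matrices are counted more than once. When $n=2$, every matrix in $\M_2^\Z(k)$ is counted twice, apart from the $O(k^{2+\ep})$ whose characteristic polynomial has the form $(x-\lambda)^2$. In both cases the formula for $|\M_n^\Z(k)|$ follows from \eqref{summed}.

If $\chi_M$ is reducible but has no integer root, then $n\ge4$ and $\chi_M$ has a monic factor $g\in\Z[x]$ of degree $d$ with $2\le d\le n-2$. There are $O(k^{d(d+1)/2})$ possibilities for $g$. By Theorem~\ref{factor theorem} they account for $O(k^{n^2-d(n-d)+\ep})$ matrices in all. Since $d(n-d)\ge2(n-2)\ge n$, this is $O(k^{D+\ep})$.
\end{proof}

\section{Matrices with a cyclic vector}
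\label{cyclic section}

In this section $1\le d\le n$. For a monic polynomial $g$ of degree $d$, let $C_g$ be its companion matrix, so that $C_ge_j=e_{j+1}$ for $j<d$. We will count lattices equipped with an endomorphism and a cyclic vector. The count factors into an arithmetic sum and a real integral, and we bound each of them uniformly in $g$.

The arithmetic sum is a value of the ideal zeta function of $\Z[x]/(g)$. The connection between such zeta functions and conjugacy classes of matrices is developed by Yun \cite{Y}, and the normal form for ideals used in the proof is essentially that of Szekeres \cite{Sz}.

\begin{lemma}
Let $g\in\Z[x]$ be monic of degree $d$, and let $\mathfrak a$ run over the lattices in $\R^d$ that contain $\Z^d$ and satisfy $C_g\mathfrak a\subset\mathfrak a$. Then $\sum_{\mathfrak a}[\mathfrak a:\Z^d]^{-1-\ep}\ll1$, uniformly in $g$.
\label{ideal lemma}
\end{lemma}

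\begin{proof}
The duals $\mathfrak a^*$ are the sublattices of finite index in $\Z^d$ that are stable under the transpose $C_g^{\mathsf T}$, and $[\Z^d:\mathfrak a^*]=[\mathfrak a:\Z^d]$. The vectors $(C_g^{\mathsf T})^je_d$ with $0\le j<d$ form a basis of $\Z^d$, so $\Z^d$ with the action of $C_g^{\mathsf T}$ is isomorphic to $\Z[x]/(g)$. Our sum is therefore $\sum_ma_g(m)m^{-1-\ep}$, where $a_g(m)$ is the number of ideals of index $m$ in $\Z[x]$ that contain $g$. The function $a_g$ is multiplicative by the Chinese remainder theorem. We claim that for primes $p$ and $\nu\ge1$,
\begin{equation}
a_g(p^\nu)\le2^d(\nu+1)^dp^{\nu-1}.
\label{local ideal count}
\end{equation}
This makes each Euler factor $1+O(p^{-1-\ep})$, and so proves the lemma.

Let $J\ni g$ be an ideal of index $p^\nu$. Let $J_j$ be the group of its elements of degree at most $j$, and let $c_j>0$ generate the group of their coefficients of $x^j$. Then $c_j\mid c_{j-1}$, $c_d=1$, and $c_0\cdots c_{d-1}=p^\nu$. The integers $b_j=c_{j-1}/c_j$ thus satisfy $\prod_{j=1}^db_j^j=p^\nu$, which leaves at most $(\nu+1)^d$ possibilities for them. We fix one.

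We show inductively that $J_j$ has a basis $c_0h_0,\dots,c_jh_j$, where $h_i\in\Z[x]$ is monic of degree $i$. Start with $h_0=1$. Given $h_0,\dots,h_{j-1}$, choose a monic $h_j\in\Q[x]$ of degree $j$ with $c_jh_j\in J$. Then $c_{j-1}(h_j-xh_{j-1})\in J_{j-1}$, and so
\begin{equation}
h_j=xh_{j-1}+\sum_{i=0}^{j-1}t_i\frac{c_i}{c_{j-1}}h_i
\label{normal form}
\end{equation}
for some integers $t_i$. In particular $h_j\in\Z[x]$. Changing $t_i$ by $b_j$ changes $c_jh_j$ by $c_ih_i\in J$, so we may take $0\le t_i<b_j$. There are thus at most $b_j^j$ choices at step $j$. Since $J_d$ generates $J$, there are at most $p^\nu$ choices for $J$ in all.

To save the last factor of $p$, let $j\ge1$ be the least index with $c_j=1$, so that $p$ divides $b_j=c_{j-1}$. Then $h_j\in J$, and the remainder of $g$ on division by $h_j$ lies in $J_{j-1}\subset p\Z[x]$. Hence $h_j$ reduces modulo $p$ to one of the at most $2^d$ monic divisors of $g$. By \eqref{normal form}, $t_{j-1}$ is the coefficient of $x^{j-1}$ in $h_j-xh_{j-1}$, so it lies in one of at most $2^d$ residue classes modulo $p$. This step therefore offers at most $2^db_j^j/p$ choices, and \eqref{local ideal count} follows.
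\end{proof}

The real integral is controlled by the fact that the characteristic polynomial of a random real matrix has a bounded density. This is a form of Harish-Chandra's bound for normalized orbital integrals. We give a short proof by block triangularization, a change of variables familiar from Edelman's work \cite{E}. Monic real polynomials of degree $d$ are identified with points of $\R^d$ through their coefficients.

\begin{lemma}
For every measurable set $\mathcal E\subset\R^d$ and every $T>0$, the real $d\times d$ matrices $A$ with $\|A\|\le T$ and $\chi_A\in\mathcal E$ form a set of volume $O(T^{d(d-1)/2}\vol\mathcal E)$.
\label{density lemma}
\end{lemma}

\begin{proof}
By scaling we may take $T=1$. The case $d=1$ is trivial. When $d=2$, write
\[
A=\begin{pmatrix}t+x&y+z\\y-z&t-x\end{pmatrix},\qquad\tr A=2t,\qquad\det A=t^2+z^2-(x^2+y^2).
\]
The map $(x,y)\mapsto x^2+y^2$ carries area to $\pi$ times length. So for each fixed $z\in[-1,1]$ the admissible $(t,x,y)$ have volume $O(\vol\mathcal E)$, as required.

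For $d\ge3$ we use induction. The matrix $A$ has an invariant plane. After permuting the coordinates so that the largest Pl\"ucker coordinate of this plane comes first, the plane is the graph of a $(d-2)\times2$ matrix $S$ with entries in $[-1,1]$. Then
\[
A=\begin{pmatrix}I&0\\S&I\end{pmatrix}\begin{pmatrix}A_1&B\\0&A_2\end{pmatrix}\begin{pmatrix}I&0\\-S&I\end{pmatrix},
\]
where $A_1$ is $2\times2$ and all blocks are bounded. Conjugation preserves volume, so the Jacobian of $(S,A_1,B,A_2)\mapsto A$ is, up to sign, the determinant of $\dot S\mapsto\dot SA_1-A_2\dot S$. That determinant is $\pm\Res(\chi_{A_1},\chi_{A_2})$. Integrating over $S$ and $B$, and applying the induction hypothesis to $A_1$ and $A_2$, we find that the volume in question is
\[
\ll\iint\one{h_1h_2\in\mathcal E}\,|\Res(h_1,h_2)|\,dh_1\,dh_2,
\]
where $h_1$ and $h_2$ are monic of degrees $2$ and $d-2$. The map $(h_1,h_2)\mapsto h_1h_2$ is at most $\binom d2$-to-one, and its Jacobian is the Sylvester determinant $\pm\Res(h_1,h_2)$. The last integral is therefore at most $\binom d2\vol\mathcal E$.
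\end{proof}

Let $\Lat_d=\GL_d(\R)/\GL_d(\Z)$ be the space of all lattices of rank $d$ in $\R^d$. We give it the measure $dL$ induced by the two-sided Haar measure $d^\times P=|\det P|^{-d}\,dP$ on $\GL_d(\R)$. Given $T,\rho\ge1$ and $L\in\Lat_d$, let $Z_g(L)$ be the number of pairs $(A,v)$ such that
\[
AL\subset L,\qquad\chi_A=g,\qquad\|A\|\le T,\qquad v\in L,\qquad|v|\le\rho,\qquad\R[A]v=\R^d.
\]

\begin{lemma}
Let $g\in\Z[x]$ be monic of degree $d$, and put $Q=\rho^dT^{d(d-1)/2}$. Then $Z_g(L)=0$ unless $\det L\le Q$. Moreover, uniformly in $g$,
\[
\int_{\Lat_d}(\det L)^{1+\ep}Z_g(L)\,dL\ll Q^{1+\ep}.
\]
\label{cyclic lemma}
\end{lemma}

\begin{proof}
Given a pair counted by $Z_g(L)$, let $P$ be the matrix with columns $v,Av,\dots,A^{d-1}v$. Then $A=PC_gP^{-1}$, $v=Pe_1$, and $L=P\mathfrak a$ for one of the lattices $\mathfrak a$ in Lemma~\ref{ideal lemma}. Hadamard's inequality gives $|\det P|\le Q$. As $\det L=|\det P|/[\mathfrak a:\Z^d]$, the first assertion follows.

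For each $\mathfrak a$, the map $P\mapsto P\mathfrak a$ is a covering of $\Lat_d$ that locally preserves measure. Hence the integral to be estimated equals
\[
\sum_{\mathfrak a}[\mathfrak a:\Z^d]^{-1-\ep}\int\one{\|PC_gP^{-1}\|\le T,\ |Pe_1|\le\rho}\,|\det P|^{1+\ep}\,d^\times P.
\]
By Lemma~\ref{ideal lemma} this is $O(Q^\ep\Omega(g))$, where for any monic real $h$ of degree $d$ we put
\[
\Omega(h)=\int\one{\|PC_hP^{-1}\|<2T,\ |Pe_1|\le\rho}\,|\det P|\,d^\times P.
\]
It suffices to show that $\Omega(h)\ll Q$ for all $h$.

The map $(P,h)\mapsto(A,v)=(PC_hP^{-1},Pe_1)$ is injective. At $P=I$ its differential satisfies
\[
\dot v=\dot Pe_1,\qquad\dot Ae_j=\dot Pe_{j+1}-C_h\dot Pe_j\quad(j<d),
\]
while $\dot Ae_d$ is $-\dot h$ plus a linear function of $\dot P$. This system is triangular, with determinant $\pm1$. Replacing $P$ by $P_0P$ replaces $(A,v)$ by $(P_0AP_0^{-1},P_0v)$, which multiplies volume by $|\det P_0|$. It follows that $dA\,dv=|\det P|\,d^\times P\,dh$ everywhere. Lemma~\ref{density lemma} now gives $\int_{\mathcal E}\Omega(h)\,dh\ll Q\vol\mathcal E$ for every measurable $\mathcal E$, and so $\Omega(h)\ll Q$ for almost all $h$. The inequality involving $h$ in the definition of $\Omega$ is strict, so $\Omega$ is lower semicontinuous by Fatou's lemma. The bound therefore holds for every $h$.
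\end{proof}

\section{Proving the key proposition}
\label{key section}

For an integral similarity class $\Or$ and a lattice $L\in\Lat_n$, define
\[
N_\Or(L,T)=\#\{A\in\Or\colon AL\subset L,\ \|A\|\le T\}.
\]
We estimate the integral of this function over the truncated space
\[
\Lat_n(R)=\{L\in\Lat_n\colon\ell(L)\le R,\ \det L\ge1/R\},
\]
by splitting off one cyclic subspace at a time. The integration over a torus in Step 3 has a counterpart in \cite[Section 3]{LSZ}. Uniformity comes from bounding the resulting covolume in terms of a short maximal vector.

\begin{lemma}
For $n\ge1$ and $1\le T\le R$, we have, uniformly in the integral class $\Or$,
\[
\int_{\Lat_n(R)}N_\Or(L,T)\,dL\ll T^{(\dim\Or)/2}R^\ep.
\]
\label{mean value}
\end{lemma}

\begin{proof}
We use induction on $n$. Since $\ep$ is arbitrary, it is enough to prove the bound with $R^{O(\ep)}$ in place of $R^\ep$, where the constant in the exponent depends only on $n$. Let $g$ be the minimal polynomial of $\Or$, and put $d=\deg g$ and $r=n-d$.

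{\em$\bullet$ Step 1: marking a maximal vector.} Let $\rho=cR$, where $c\ge1$ is a large constant depending only on $n$, and let $Q=\rho^dT^{d(d-1)/2}$. By \eqref{ball count}, a lattice $L\in\Lat_n(R)$ has $\gg\rho^n/\det L$ points of length at most $\rho$. The number of these in any proper subspace is
\[
\ll\frac{\rho^{n-1}}{\ell_1\cdots\ell_{n-1}}\ll\frac{\rho^n}{c\det L}.
\]
If $c$ is large enough, every $A\in\Or$ therefore has $\gg\rho^n/\det L$ maximal vectors $v\in L$ with $|v|\le\rho$. Let $N'(L)$ be the number of pairs $(A,v)$ in which $A$ is counted by $N_\Or(L,T)$ and $v$ is such a vector. Then
\begin{equation}
\int_{\Lat_n(R)}N_\Or(L,T)\,dL\ll\rho^{-n}\int_{\Lat_n(R)}N'(L)\det L\,dL.
\label{marked}
\end{equation}
If $r=0$, then $N'(L)=Z_g(L)$ and $\det L\le R^\ep(\det L)^{1+\ep}$. Lemma~\ref{cyclic lemma} bounds \eqref{marked} by $O(T^{n(n-1)/2}R^{O(\ep)})$, as required. This covers the case $n=1$.

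From now on assume that $r\ge1$. Let $\Or'$ be the integral class of $r\times r$ matrices obtained by deleting the first invariant factor of $\Or$. By \eqref{dimension},
\begin{equation}
\tfrac12\dim\Or=\tfrac12d(d-1)+(d-1)r+\tfrac12\dim\Or'.
\label{dimension recursion}
\end{equation}

{\em$\bullet$ Step 2: unfolding.} Each pair $(A,v)$ determines a primitive sublattice $L\cap\R[A]v$ of rank $d$, and we sort the pairs accordingly. For $L_1\in\Lat_d$, $L_2\in\Lat_r$, and a real $d\times r$ matrix $Y$, put
\[
L_Y=\{(x+Yy,\,y)\colon x\in L_1,\ y\in L_2\},
\]
a lattice of determinant $\det L_1\det L_2$. It depends on $Y$ only modulo the lattice $H=\Hom(L_2,L_1)$ in $\R^{d\times r}$. Let $\Phi(L,\Lambda)\ge0$ be a measurable function of a lattice $L$ and a primitive sublattice $\Lambda$ of rank $d$, invariant under orthogonal transformations. Then
\begin{equation}
\int_{\Lat_n}\sum_\Lambda\Phi(L,\Lambda)\,dL=c_{n,d}\int_{\Lat_d}\int_{\Lat_r}\int_{\R^{d\times r}/H}\Phi(L_Y,L_1\times\{0\})\,dY\,dL_2\,dL_1,
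\label{unfolding}
\end{equation}
where $dY$ is Lebesgue measure and $c_{n,d}$ is a constant. Indeed, the space of pairs $(L,\Lambda)$ is the quotient of $\GL_n(\R)$ by the block upper triangular subgroup of $\GL_n(\Z)$. Formula \eqref{unfolding} then comes from the standard decomposition
\[
P=K\begin{pmatrix}I&Y\\0&I\end{pmatrix}\begin{pmatrix}P_1&0\\0&P_2\end{pmatrix},\qquad K\in\mathrm O(n),
\]
in which Haar measure is a constant multiple of $dK\,dY\,d^\times P_1\,d^\times P_2$.

We apply \eqref{unfolding} to the right-hand side of \eqref{marked}. A pair belonging to $(L_Y,L_1\times\{0\})$ has the form
\[
A=\begin{pmatrix}A_1&B\\0&A_2\end{pmatrix},\qquad v=(v_1,0),
\]
where each block has norm at most $T$. Define the linear map $\phi(Y)=A_1Y-YA_2$, and let $W$ be its image. The condition $AL_Y\subset L_Y$ says that
\[
A_1L_1\subset L_1,\qquad A_2L_2\subset L_2,\qquad B+\phi(Y)\in H.
\]
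Because $v$ is maximal, we have $A_2\in\Or'$, and $\R^d\times\{0\}$ has an $A$-invariant complement. This complement is the graph of some $d\times r$ matrix $Y_0$, and its invariance means that $B=-\phi(Y_0)$. Hence $B\in W$. In summary, $(A_1,v_1)$ is counted by $Z_g(L_1)$, the matrix $A_2$ is counted by $N_{\Or'}(L_2,T)$, and once these are fixed, the number of choices for $B$ has integral over $Y$ at most
\[
\mathcal J=\int_{\R^{d\times r}/H}\#\{B\in W\colon\|B\|\le T,\ B+\phi(Y)\in H\cap W\}\,dY.
\]

{\em$\bullet$ Step 3: the upper right block.} We claim that
\begin{equation}
\mathcal J\ll T^{(d-1)r}\rho^r/\det L_2.
\label{corner bound}
\end{equation}
Since $\phi(H)\subset H$, the group $H\cap W$ is a lattice of full rank in $W$, and $\phi$ induces a surjective homomorphism of tori $\R^{d\times r}/H\to W/(H\cap W)$. Such a homomorphism carries Haar probability measure to Haar probability measure. Therefore, using \eqref{duality},
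\begin{equation}
\mathcal J=\frac{\det H}{\det(H\cap W)}\vol\{B\in W\colon\|B\|\le T\}\ll\frac{T^{\dim W}}{\det(H^*\cap W^\perp)}.
\label{torus integral}
\end{equation}
Identify the dual of $\R^{d\times r}$ with $\R^{r\times d}$ by the pairing $\tr(\xi Y)$. Then $H^*=\Hom(L_1,L_2)$ and $W^\perp=\{\xi\colon\xi A_1=A_2\xi\}$. The vector $v_1$ generates $\R^d$ as a module isomorphic to $\R[x]/(g)$, and $g(A_2)=0$. So the evaluation map $\xi\mapsto\xi v_1$ is an isomorphism from $W^\perp$ to $\R^r$, and in particular $\dim W=(d-1)r$. This map expands lengths by a factor of at most $|v_1|\le\rho$, and it sends $H^*\cap W^\perp$ to a sublattice of $L_2$. Hence
\[
\det L_2\le\rho^r\det(H^*\cap W^\perp),
\]
and \eqref{corner bound} follows from \eqref{torus integral}.

{\em$\bullet$ Step 4: conclusion.} Suppose that $L_Y\in\Lat_n(R)$ and $Z_g(L_1)\ne0$. As $L_2$ is a projection of $L_Y$, we have $\ell(L_2)\le R$. Thus $\det L_2\le R^r$, and so $\det L_1\ge R^{-1-r}\ge R^{-n}$. On the other hand $\det L_1\le Q$ by Lemma~\ref{cyclic lemma}, which shows that $L_2\in\Lat_r(RQ)$. The factor $\det L_2$ in \eqref{corner bound} cancels against the one in the weight $\det L_Y=\det L_1\det L_2$, and $\det L_1\le R^{n\ep}(\det L_1)^{1+\ep}$. The right-hand side of \eqref{marked} is therefore
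\[
\ll\rho^{r-n}\,T^{(d-1)r}R^{n\ep}\int_{\Lat_d}(\det L_1)^{1+\ep}Z_g(L_1)\,dL_1\int_{\Lat_r(RQ)}N_{\Or'}(L_2,T)\,dL_2.
\]
By Lemma~\ref{cyclic lemma} and the induction hypothesis, this is
\[
\ll\rho^{-d}\,T^{(d-1)r}R^{n\ep}\,Q^{1+\ep}\,T^{(\dim\Or')/2}(RQ)^\ep\ll T^{(\dim\Or)/2}R^{O(\ep)},
\]
where the last step uses \eqref{dimension recursion} and the definition of $Q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key proposition}]
We may assume that $\Or$ is integral, since otherwise it contains no integer matrix. Fix an open neighborhood $\mathcal U$ of the identity in $\GL_n(\R)$ on which $P\mapsto P\Z^n$ is injective, $\|P^{\pm1}\|\le2$, and $|\det P|\ge1/2$. Put $T=R=4nk$. For $P\in\mathcal U$, the lattice $P\Z^n$ lies in $\Lat_n(R)$. If $M\in\M_n(k)\cap\Or$, then $PMP^{-1}$ lies in $\Or$, maps $P\Z^n$ into itself, and has norm at most $T$. Thus $N_\Or(P\Z^n,T)\ge|\M_n(k)\cap\Or|$ for every $P\in\mathcal U$, and Lemma~\ref{mean value} gives
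\[
|\M_n(k)\cap\Or|\int_{\mathcal U}d^\times P\le\int_{\Lat_n(R)}N_\Or(L,T)\,dL\ll k^{(\dim\Or)/2+\ep}.
\]
The integral on the left is a positive number depending only on $n$. This proves the proposition, and with it Theorems~\ref{main theorem} and~\ref{factor theorem} and Corollary~\ref{main corollary}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} T. C. Anderson and E. M. O'Dorney, \emph{Galois groups of random integer matrices}, arXiv:2506.06463.

\bibitem{ACZ} A. Ayyad, T. Cochrane, and Z. Zheng, \emph{The congruence $x_1x_2\equiv x_3x_4\pmod p$, the equation $x_1x_2=x_3x_4$, and mean values of character sums}, J. Number Theory \textbf{59} (1996), 398--413.

\bibitem{BGS} T. Browning, F. Gundlach, and W. Sawin, \emph{Counting matrices with given characteristic polynomial}, arXiv:2610.18226.

\bibitem{C} J. W. S. Cassels, \emph{An Introduction to the Geometry of Numbers}, Springer, 1959.

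\bibitem{D} H. Davenport, \emph{On a principle of Lipschitz}, J. London Math. Soc. \textbf{26} (1951), 179--183; corrigendum, \textbf{39} (1964), 580.

\bibitem{DRS} W. Duke, Z. Rudnick, and P. Sarnak, \emph{Density of integer points on affine homogeneous varieties}, Duke Math. J. \textbf{71} (1993), 143--179.

\bibitem{E} A. Edelman, \emph{The probability that a random real Gaussian matrix has $k$ real eigenvalues, related distributions, and the circular law}, J. Multivariate Anal. \textbf{60} (1997), 203--232.

\bibitem{EMS} A. Eskin, S. Mozes, and N. Shah, \emph{Unipotent flows and counting lattice points on homogeneous varieties}, Ann. of Math. (2) \textbf{143} (1996), 253--299.

\bibitem{H} P. Habegger, \emph{Counting integral matrices with given cubic characteristic polynomial}, arXiv:2610.34973.

\bibitem{HOS} P. Habegger, A. Ostafe, and I. E. Shparlinski, \emph{Integer matrices with a given characteristic polynomial and multiplicative dependence of matrices}, arXiv:2203.03880.

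\bibitem{Hall} P. Hall, \emph{The Eulerian functions of a group}, Quart. J. Math. \textbf{7} (1936), 134--151.

\bibitem{K} Y. R. Katznelson, \emph{Singular matrices and a uniform bound for congruence groups of $\mathrm{SL}_n(\Z)$}, Duke Math. J. \textbf{69} (1993), 121--136.

\bibitem{LSZ} C. Luo, X. Song, and Y. Zeng, \emph{Invariant flags and integral matrices with prescribed characteristic polynomial}, arXiv:2611.23031.

\bibitem{MW} G. Martin and E. B. Wong, \emph{The number of $2\times2$ integer matrices having a prescribed integer eigenvalue}, Algebra Number Theory \textbf{2} (2008), 979--1000.

\bibitem{R} I. Rivin, \emph{Counting reducible matrices, polynomials, and surface and free group automorphisms}, preprint, 2006.

\bibitem{Sch} W. M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. \textbf{35} (1968), 327--339.

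\bibitem{Shi} S. Shi, \emph{On the equation $n_1n_2=n_3n_4$ and mean value of character sums}, J. Number Theory \textbf{128} (2008), 313--321.

\bibitem{Sie} C. L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. (2) \textbf{46} (1945), 340--347.

\bibitem{Sz} G. Szekeres, \emph{A canonical basis for the ideals of a polynomial domain}, Amer. Math. Monthly \textbf{59} (1952), 379--386.

\bibitem{Y} Z. Yun, \emph{Orbital integrals and Dedekind zeta functions}, in The Legacy of Srinivasa Ramanujan, Ramanujan Math. Soc. Lect. Notes Ser. \textbf{20} (2013), 399--420.

\end{thebibliography}

\end{document}
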